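\documentclass[journal]{IEEEtran}

\usepackage[cmex10]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem*{theoremmain}{Theorem 1}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{dfn}{Definition}
\newtheorem{clm}{Claim}

\newcommand{\E}{\mathrm{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\JS}{\mathrm{JS}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Bounds for Gossip with Short Messages\\ on Directed Dynamic Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Algebraic gossip delivers $n$ values to all $n$ nodes in $O(n)$ rounds on any sequence of strongly connected directed graphs, but each of its messages carries a header of $n$ coefficients. It has been open whether linear time is possible with short messages, because the known superlinear lower bounds restrict what nodes may send. We prove a lower bound with no such restriction. With $\ell$-bit values and $b$-bit messages, every protocol needs $\Omega\big(n\,(n\ell/(b^2\log^4 n))^{1/3}\big)$ rounds, even when the graphs are fixed in advance and have in- and out-degree at most two. For logarithmic messages this is $\tilde\Omega(n^{4/3})$, and we show that merely counting the nodes takes as long. The bound determines the message length needed for near-linear time: it is $\tilde\Theta(\sqrt{n\ell})$ for $\log n\le\ell\le n$. In particular, a linear-time protocol can have constant relative overhead only if its messages have $\tilde\Omega(n)$ bits, as those of algebraic gossip do. The proof makes the links that keep the network connected indistinguishable from decoy links that carry little information.
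\end{abstract}

\begin{IEEEkeywords}
Gossip, Algebraic Gossip, Network Coding, Dynamic Networks, Coding Overhead, Lower Bounds.
\end{IEEEkeywords}

\section{Introduction}\label{sec:intro}

In all-to-all dissemination, each of $n$ nodes starts with an $\ell$-bit value and must learn all the others. \emph{Algebraic gossip}, due to Deb, M\'edard, and Choute \cite{DMC}, solves this task without any knowledge of the topology: a node always sends a random linear combination of what it has heard. Borokhovich, Avin, and Lotker \cite{BAL} proved that it stops after $\Theta(n)$ rounds on every graph of bounded degree. Haeupler \cite{Hae} showed that the linear bound survives when links are directed and an adversary replaces the graph in every round. On a fixed graph, linear time can also be achieved by pipelining. It is on changing graphs that coding is the only known way to achieve it.

These results count rounds and do not charge for message length. A coded message must say which combination it contains, so it has $\ell+n$ bits or more. When the values are short, nearly all of the bandwidth is spent on this header. We ask whether some other protocol, linear or not, is as fast and as robust as algebraic gossip while sending short messages.

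Dissemination with short messages is a central problem in the dynamic network model of Kuhn, Lynch, and Oshman \cite{KLO}. Flooding the values one at a time takes $O(n^2)$ rounds. Haeupler and Karger \cite{HK} accounted for the header by coding over blocks of values. On undirected graphs they obtain $O(n^2/\log n)$ rounds with logarithmic messages, and near-linear time with messages of about $\sqrt{n\ell}$ bits.

Superlinear lower bounds are known for restricted protocols. Following \cite{KLO}, Dutta \emph{et al.} \cite{DPRSV} proved that protocols that only forward values need $\Omega(n^2/\log n)$ rounds against an adversary that sees each round's messages before choosing the graph. Haeupler and Kuhn \cite{HKu} extended this method to several variants, including coding at the source only. Augustine \emph{et al.} \cite{AALPR} treated particular classes of forwarding protocols under oblivious adversaries. None of these bounds allows intermediate nodes to code. The bounds that do apply to all protocols, such as those of Kuhn and Oshman \cite{KO} and of Yu, Zhao, and Jahja \cite{YZJ}, concern networks of small diameter and are at most linear in $n$. To our knowledge, no earlier result excludes an $O(n)$-round protocol with $O(\log n)$-bit messages, on either directed or undirected dynamic graphs.

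\subsection*{Overview of Our Results}

We exclude such a protocol on directed graphs. Nodes may compute arbitrary functions, have unlimited memory, and share random bits.

\begin{theorem}\label{thm:main}
Let $b\ge\log n$. Every protocol with $b$-bit messages for all-to-all dissemination of $\ell$-bit values on strongly connected dynamic graphs needs
\[
\Omega\left(n\Big(\frac{n\ell}{b^2\log^4 n}\Big)^{1/3}\right)
\]
rounds. This holds for an oblivious adversary and for graphs with in-degree and out-degree at most $2$.
\end{theorem}

For logarithmic values and messages the bound is $\Omega(n^{4/3}/\log^{5/3}n)$ (Corollary~\ref{cor:log}). Linear time requires $b=\Omega(\sqrt{n\ell}/\log^2n)$ (Corollary~\ref{cor:header}). This requirement is tight up to logarithmic factors, since the method of \cite{HK} carries over to directed graphs (Theorem~\ref{thm:upper}). So the overhead of a linear-time protocol can be comparable to its payload only when $\ell=\tilde\Omega(n)$. Up to logarithmic factors, this is the range in which algebraic gossip already has that property.

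Second, the slowdown is not caused by the length of the output. In Theorem~\ref{thm:count} we show that computing the number of nodes with logarithmic messages takes $\Omega(n^{4/3}/\log^2n)$ rounds.

Both results follow from one estimate (Theorem~\ref{thm:info}). We construct a random dynamic network in which a linear number of nodes together learn only $\tilde O\big((1+T/n)^3b^2\big)$ bits about the inputs in $T$ rounds. A path leads to them in every round, but each relay on it also hears many decoys, and it cannot tell which of its inputs came from the path. If it forwards a few inputs, it mostly forwards decoys. If it mixes many, it has no room to say which ones it mixed. Lemma~\ref{lem:relay} turns this dilemma into a bound for every function the relay might compute. The idea of occupying a bottleneck with a small, repeatedly used stock of data appears, for forwarding protocols, in the ``blocker'' tokens of \cite{AALPR}.

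Section~\ref{sec:prelim} defines the model. Section~\ref{sec:relay} analyzes a single relay. Section~\ref{sec:general} builds the network, proves Theorem~\ref{thm:main}, and discusses tightness. Section~\ref{sec:count} treats counting, and Section~\ref{sec:concl} lists what remains open. Three proofs that follow known methods are in the Appendix.

\section{Preliminaries and Models}\label{sec:prelim}

\subsection{Network and Time Model}

A \emph{dynamic network} is a sequence $G_1,G_2,\ldots$ of strongly connected directed graphs on the same $n$ nodes. The adversary is \emph{oblivious}: it fixes the sequence before the execution. Rounds are synchronous. In round $\tau$ every node first chooses one message of $b\ge\log n$ bits, and then receives the multiset of messages chosen by its in-neighbors in $G_\tau$. It is told nothing else about $G_\tau$.

Logarithms are to base $2$, $n$ is sufficiently large, and $\tilde O,\tilde\Omega,\tilde\Theta$ hide powers of $\log n$. We write $[k]=\{1,\ldots,k\}$.

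\subsection{Gossip Protocols}

Nodes have distinct identifiers of $O(\log n)$ bits and know $n$. A \emph{protocol} specifies each message as an arbitrary function of the node's identifier, its input, everything it received in earlier rounds, and a shared random string $\omega$. The string $\omega$ also supplies any private coins.

A node may ignore all but one randomly chosen incoming message. Our lower bounds therefore also cover uniform \texttt{PULL} gossip over one-way links.

\subsection{Algebraic Gossip}

Suppose that $k$ blocks of $\beta$ bits are numbered $1,\ldots,k$, and that each block and its number are known to some node. In algebraic gossip over $\mathbb F_2$, a node sends a uniformly random element of the span of the equations it holds. A message has $k+\beta$ bits. We recall the short proof of the following bound in the Appendix.

\begin{lemma}[\cite{Hae}]\label{lem:rlnc}
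On every dynamic network, algebraic gossip delivers all $k$ blocks to all nodes within $8(n+k)$ rounds with probability at least $1-2^{-n}$.
\end{lemma}

\subsection{The Gossip Stopping Problem}

\begin{dfn}
A protocol solves a task in $T$ rounds if, for every dynamic network and every input, with probability at least $9/10$ all nodes output the correct answer after round $T$.
\end{dfn}

A lower bound in this sense also bounds the high probability stopping time. By Markov's inequality it bounds the expected stopping time as well, up to a factor of $10$.

\subsection{Information Measures}

We use the standard properties of entropy $H$, mutual information $I$, and relative entropy $\KL$, all in bits \cite{CT}. In particular, if $Z$ has law $P_a$ given $A=a$, then for every distribution $Q$,
\begin{equation}\label{eq:var}
I(A;Z)\le \E\,\KL(P_A\,\|\,Q).
\end{equation}
The Jensen--Shannon divergence $\JS(P_0,P_1)$ is the value of $I(A;Z)$ when $A$ is a fair bit.

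The next lemma is a variant of the usual comparison between relative entropy and Hellinger distance under a bounded likelihood ratio \cite{BM}. It is proved in the Appendix.

\begin{lemma}\label{lem:smooth}
Let $(P_a)_{a\in\{0,1\}^b}$ be distributions on a finite set, and let $4\le N\le2^b$. For every $a'$ there is a distribution $Q$ such that, for all $a$,
\[
\KL(P_a\,\|\,Q)\le 18\,b\,\JS(P_a,P_{a'})+6b/N .
\]
\end{lemma}

\section{Bound for a Single Relay via Exchangeability}\label{sec:relay}

We first study one node, the \emph{relay}, in isolation. In each round it hears one of two possible senders, selected by a coin. An observer knows all the senders except those heard in a random $1/d$ fraction of the rounds. We show that each message of the relay tells the observer only $O(b^2/d)$ bits about these hidden senders. The senders may be strongly dependent, as they will be in the network. We assume only that their joint law is symmetric.

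\begin{dfn}[Relay experiment]\label{def:exp}
Let $d,h\ge2$, $N=dh\le2^b$, and $K=2dh^2$. Split the rounds $1,\ldots,N$ into $h$ consecutive \emph{windows} of length $d$. The experiment has the following random ingredients.
\begin{itemize}
\item A \emph{context} $\Gamma$, which determines a set $S\subseteq[h]$.
\item \emph{Scripts} $U_1,\ldots,U_K$, each a sequence of $N$ messages. Given $\Gamma$ they are exchangeable, that is, their joint law is invariant under permutations.
\item A uniform round $\rho_t$ in window $t$, called a \emph{turn}, for each $t\in[h]$, and fair bits $\xi_1,\ldots,\xi_N$. These are independent of each other and of $(\Gamma,U)$.
\end{itemize}
In round $\tau$ the relay hears $U_{2\tau-\xi_\tau}(\tau)$. Its own message $O_\tau\in\{0,1\}^b$ is a function of $\Gamma$ and of what it heard before round $\tau$.

Put $\eta_t=\xi_{\rho_t}$. The \emph{hidden scripts} are $R_t=U_{2\rho_t-\eta_t}$, and the \emph{hidden messages} are $M_t=R_t(\rho_t)$. The \emph{view} $V$ consists of $\Gamma$, $\rho$, $\eta$, and the $K-h$ scripts that are not hidden. The \emph{output} is $Z=(O_{\rho_t})_{t\in S}$.
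\end{dfn}

The scripts $U_{2N+1},\ldots,U_K$ are never heard. They give the observer additional samples from the population of senders.

\begin{lemma}\label{lem:relay}
In the relay experiment,
\[
I(M;Z\mid V)\le \frac{43\,b^2}{d}\,\E|S| .
\]
\end{lemma}

\begin{proof}
We condition on $\Gamma$ throughout and write $s=|S|$. If $s=0$ there is nothing to prove, so let $s\ge1$. The plan is to treat the hidden messages one at a time, compare the effect of each with the effect of one coin, and show that $Z$ cannot depend much on many coins.

\emph{Step 1: Separating the hidden messages.}
For $2N-h\le k\le K-h$, let $V_k$ consist of $\rho$, $\eta$, and the first $k$ scripts that are not hidden. The output is a function of $V_k$, $M$, and the bits $\xi_\tau$ outside the turns. Those bits are independent of $(V,R)$. Hence $H(Z\mid V,M)=H(Z\mid V_k,M)$, and so $I(M;Z\mid V)\le I(M;Z\mid V_k)$.

Let $R_{-t}$ denote the hidden scripts other than $R_t$. By the chain rule, and since conditioning does not increase entropy,
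\begin{align}
I(M;Z\mid V_k)&\le\sum_t\big[H(M_t\mid V_k)-H(M_t\mid V_k,R_{-t},Z)\big]\notag\\
&=\sum_t I(M_t;R_{-t}\mid V_k)\notag\\
&\quad+\sum_t I(M_t;Z\mid V_k,R_{-t}).\label{eq:split}
\end{align}

\emph{Step 2: Choosing $k$.}
We use a telescoping argument familiar from correlation rounding \cite{RT}. Put
\[
u_\tau(k)=H\big(U_{k+1}(\tau)\mid U_1,\ldots,U_k\big)\in[0,b].
\]
The scripts are exchangeable and independent of $(\rho,\eta)$, so
\[
I(M_t;R_{-t}\mid V_k)=\E\big[u_{\rho_t}(k)-u_{\rho_t}(k+h-1)\big].
\]
Summed over all admissible $k$, this telescopes to at most $(h-1)b$. There are more than $K-2N=2dh(h-1)$ admissible values. We can therefore fix $k$ so that the first sum in \eqref{eq:split} is at most $b/d$.

\emph{Step 3: From a message to a coin.}
Fix $t$ and condition on $(V_k,R_{-t})$. For $a\in\{0,1\}^b$, let $P_a$ be the law of $Z$, over the bits outside the turns, when the relay hears $a$ in round $\rho_t$. Let $M'_t=U_{2\rho_t-(1-\eta_t)}(\rho_t)$ be the other message it could have heard in that round. The conditioning determines both the family $(P_a)$ and $M_t'$. By \eqref{eq:var} and Lemma~\ref{lem:smooth},
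\begin{equation}\label{eq:coin}
I(M_t;Z\mid V_k,R_{-t})\le18\,b\,J_t+6b/N,
\end{equation}
where $J_t=\E\,\JS(P_{M_t},P_{M'_t})$.

The family $(P_a)$ and the unordered pair $\{M_t,M_t'\}$ are also determined by $(U,\rho,\eta_{-t})$. Given these variables, $\eta_t$ is a fair bit that selects a member of the pair. Thus
\[
J_t=I(\eta_t;Z\mid U,\rho,\eta_{-t}).
\]

\emph{Step 4: The coins share $sb$ bits.}
We show that
\begin{equation}\label{eq:budget}
\sum_tJ_t\le \frac{sb}{d-1}.
\end{equation}
It suffices to prove this for each fixed value of $U$. Then $O_\tau$ is a function of $\xi_{<\tau}$ alone. Let $B_t$ be the bits of window $t$, and let $Z_{>t}$ be the part of $Z$ sent in later windows. Define
\begin{align*}
C_t&=(\rho_{>t},\eta_{>t},B_{<t}),\\
A_t&=I(B_t;Z_{>t}\mid C_t),\\
\Phi_t&=H(Z_{>t}\mid\rho_{>t},\eta_{>t},B_{\le t}).
\end{align*}
The turn $\rho_t$ is uniform in window $t$ and independent of $(\xi,C_t,Z_{>t})$. The chain rule over the rounds of that window gives
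\begin{equation}\label{eq:avg}
I(\eta_t;Z_{>t}\mid\rho_t,\xi_{<\rho_t},C_t)=A_t/d .
\end{equation}

We draw two consequences from \eqref{eq:avg}. Both use the fact that $\eta_t$ remains a fair bit when $\xi_{<\rho_t}$ is added to the conditioning, so that adding it cannot decrease the information about $\eta_t$.

First, add $\xi_{<\rho_t}$ to the conditioning in $J_t$. This determines $\eta_{<t}$ and all messages of the relay up to and including round $\rho_t$. The turns $\rho_{<t}$ are independent of the remaining variables and can be dropped. What is left is the left side of \eqref{eq:avg}, so $J_t\le A_t/d$.

Second, $I(\eta_t;Z_{>t}\mid\rho_t,C_t)\le A_t/d$. Therefore
\begin{align*}
\Phi_{t-1}&\ge H(Z_{>t}\mid C_t,\rho_t,\eta_t)\\
&\ge H(Z_{>t}\mid C_t)-A_t/d\\
&=\Phi_t+A_t-A_t/d .
\end{align*}
Together these give $(d-1)J_t\le\Phi_{t-1}-\Phi_t$. Since $\Phi_0\le sb$ and $\Phi_h=0$, summing proves \eqref{eq:budget}.

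Combining Step 2 with \eqref{eq:split}, \eqref{eq:coin}, and \eqref{eq:budget},
\[
I(M;Z\mid V)\le\frac bd+\frac{18sb^2}{d-1}+\frac{6b}{d}\le\frac{43\,sb^2}{d}.
\]
Averaging over $\Gamma$ completes the proof.
\end{proof}

\section{Gossip with Arbitrary Protocols}\label{sec:general}

We now place every relay of a network in the situation of Definition~\ref{def:exp}. The observer has to be given the scripts of the decoys, and a larger $d$ requires more decoys. To balance these two costs we use stages with $d=2,4,8,\ldots$ in series. The decoys of one stage receive private information only through the previous stage. So from each stage to the next, the number of messages given to the observer doubles, while the bound on the information in each is halved.

\subsection{The Network}

Let $m=\lfloor n/10\rfloor$. The following nodes and edges do not change over time.
\begin{itemize}
\item The \emph{trunk} is a directed path $p_1\to p_2\to\cdots$ with $n-7m\ge3m$ nodes. Its last $2m$ nodes are called \emph{feeders}.
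\item There are two \emph{wings}, left and right. Each has $m$ \emph{middle nodes} $w_1,\ldots,w_m$, a path of \emph{collectors} $q_1\to\cdots\to q_{2m}$, and the edges $w_i\to q_i$. Each of the $2m$ middle nodes has an incoming edge from its own feeder.
\item There are up to $m$ \emph{terminals}. Terminal $i\in[m]$, if present, has an edge from $p_i$. It is attached to one or both wings by an edge to $q_{m+i}$.
\end{itemize}
With all terminals present there are exactly $n$ nodes. The terminals matter only in Section~\ref{sec:count}.

Given a number of rounds $T$, we choose three parameters:
\begin{itemize}
\item $D$ is the largest power of two that is at most $m/(3\log n)$;
\item $h$ is the smallest power of two that is at least $\max\{2,T/D\}$;
\item $L=\max\{0,\log(D/h^2)\}$.
\end{itemize}
Then $L\le\log n$ and $h=O((1+T/n)\log n)$. Also $D\le2^Lh^2$, with equality if $L\ge1$. We describe $h$ \emph{epochs} of $D$ rounds each, which cover the first $T$ rounds. Afterwards the last graph is repeated.

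Each wing has $L$ \emph{stages}. A stage owns $3D$ middle nodes, namely $2D$ \emph{buffers} and $D$ \emph{relays}. This is possible because $3DL\le m$. Consider stage $j$, and put $d=2^j$ and $N=dh$. Note that $N$ divides $D$ and $2N\le D$. All random choices below are independent.

\emph{Buffers.} For each epoch, order the $2D$ buffers uniformly at random. For $\tau\in[D]$, the $\tau$th buffer is \emph{live} in round $\tau$ of the epoch. The next $2N$ buffers form the \emph{pool} of the epoch. They are grouped into $N$ consecutive pairs, numbered modulo $N$.

\emph{Relays.} Split each epoch into \emph{batches} of $N$ rounds, and each batch into $h$ windows of $d$ rounds. Each batch has its own $d$ relays, numbered $1,\ldots,d$. Over all epochs this uses $h\cdot(D/N)\cdot d=D$ relays. In each window, match the $d$ rounds to these $d$ relays uniformly at random. The round matched to a relay is its \emph{turn}.

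\emph{Chain edges.} In every round, each wing contains the path
\[
q_{2m}\to a_1\to g_1\to a_2\to g_2\to\cdots\to a_L\to g_L\to p_1,
\]
where $a_j$ is the live buffer of stage $j$ and $g_j$ is the relay of stage $j$ whose turn it is. If $L=0$, the path is $q_{2m}\to p_1$.

\emph{Decoy edges.} In round $\tau$ of its batch, unless that round is its turn, relay number $u$ has an incoming edge from one member of pool pair $\tau+u$. A fresh fair bit, called a \emph{noise bit}, selects the member.

Every node is reachable from $p_1$. Every node also reaches the last collector of some wing, and from there it reaches $p_1$ along the chain. So all the graphs are strongly connected. A live buffer is not in the pool, and different relays use different pairs in the same round. So each middle node has at most one incoming and one outgoing edge besides its fixed ones, and all in- and out-degrees are at most $2$.

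\subsection{The Information That Reaches the Trunk}

Let $X$ consist of the inputs of the left collectors and the set of terminals attached to the left wing. Define $Y$ in the same way for the right wing. All identifiers and all other inputs are fixed. The pair $(X,Y)$ may have any joint distribution that is independent of $\omega$ and of the random choices above. Let $\Pi$ be the sequence of messages sent to $p_1$ by the two wings in the first $T$ rounds. Everything the trunk nodes see is a function of $(\Pi,\omega)$.

\begin{theorem}\label{thm:info}
For every protocol,
\[
I(X,Y;\Pi\mid\omega)=O\big((1+T/n)^3\,b^2\log^4n\big).
\]
\end{theorem}

\begin{proof}
We give an observer more than $\Pi$ and bound what it learns in each epoch.

For each stage, with its parameter $d$, draw a uniformly random sequence of $2dh^2\le2D$ distinct buffers, called the \emph{reserve}. For each turn of each relay, draw a fair \emph{spare bit}. These choices have no effect on the execution. The \emph{schedule} $\Sigma$ consists of all buffer orders, all turns, the reserves, and the spare bits. It does not include the noise bits.

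A buffer is \emph{watched} if it is in the reserve or in the pool of any epoch. A stage has at most
\begin{equation}\label{eq:watched}
2dh^2+h\cdot2N=4dh^2
\end{equation}
watched buffers. The \emph{record} of an epoch consists of the messages sent in that epoch along chain edges to watched buffers or to $p_1$. The records and $\Sigma$ determine $\Pi$, and $\Sigma$ is independent of $(X,Y,\omega)$. Hence
\begin{equation}\label{eq:records}
I(X,Y;\Pi\mid\omega)\le I(X,Y;\text{all records}\mid\omega,\Sigma).
\end{equation}

Fix an epoch. Let $\cF$ consist of $\omega$, $\Sigma$, and the records of all earlier epochs. The \emph{script} of a buffer is the sequence of messages it would send in this epoch if, during this epoch, it heard only its feeder.

\begin{clm}\label{clm:local}
\begin{enumerate}
\item $\cF$ determines the feeders' messages up to the end of the epoch, and the scripts of all watched buffers.
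\item These feeder messages, and the scripts of all buffers, are functions of $X$, $Y$, $\omega$, and the graphs of earlier epochs.
\item Every message that a relay receives from a buffer in this epoch is the one given by that buffer's script.
\end{enumerate}
\end{clm}

\begin{proof}
Messages enter the trunk only at $p_1$, and each feeder is at distance at least $m\ge D$ from $p_1$. So nothing that enters the trunk during the epoch affects a feeder's messages in that epoch. What entered earlier is in the earlier records. Apart from its feeder, a buffer hears only one chain edge in each round in which it is live, and for a watched buffer these messages are recorded. This proves the first two parts.

For the third part, a pool buffer is never live in the epoch, so it follows its script throughout. Any other buffer is heard by a relay only in its live round. It chooses its message for that round before it receives the chain message.
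\end{proof}

Let $g$ be a relay whose batch lies in this epoch. Let $S_g\subseteq[h]$ be the set of its turns at which its message is recorded, and let $Z_g$ be the sequence of these messages. Let $\cU$ denote the scripts of all buffers.

\begin{clm}\label{clm:embed}
If $g$ belongs to stage $j$, then
\[
H(Z_g\mid\cF)-H(Z_g\mid\cF,\cU)\le 43\,b^2\,2^{-j}\,\E|S_g| .
\]
\end{clm}

\begin{proof}
We exhibit a relay experiment with $d=2^j$. Here $N\le n\le2^b$, as required.

Let $\Gamma$ consist of $\omega$, $S_g$, and the messages of the feeder of $g$ up to the end of the epoch. Before its batch, $g$ hears only this feeder. So its messages in the batch are functions of $\Gamma$ and of what it has heard from buffers. Let $\rho_1,\ldots,\rho_h$ be its turns. Let $\xi_\tau$ be its noise bit in round $\tau$ of the batch, or its spare bit if $\tau$ is a turn.

Form a list of $K=2dh^2$ distinct buffers in four steps.
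\begin{enumerate}
\item In positions $2\tau-1$ and $2\tau$, for $\tau\in[N]$, put pool pair $\tau+u$, where $u$ is the number of $g$. Order the pair so that a bit $\xi$ selects position $2\tau-\xi$.
\item In position $2N+t$, for $t\in[h]$, put the buffer that is live at turn $\rho_t$.
\item Fill the remaining positions with the first members of the reserve that are not yet listed.
\item For each $t$, swap positions $2\rho_t-\xi_{\rho_t}$ and $2N+t$.
\end{enumerate}
Let $U_i$ be the script of the $i$th listed buffer, restricted to the batch. By Claim~\ref{clm:local}, the relay hears $U_{2\tau-\xi_\tau}(\tau)$ in every round $\tau$ of the batch. The hidden scripts are those of the buffers that are live at its turns. All other listed buffers are watched.

It remains to check independence and exchangeability. Let $\Theta$ consist of $\rho$, $\xi$, the reserve of stage $j$, and the order of the buffers of stage $j$ in this epoch. Let $\cH$ consist of $X$, $Y$, $\omega$, the graphs of earlier epochs, and, if $j<L$, the set of watched buffers of stage $j+1$. Then $\Theta$ is independent of $\cH$.

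In fact $\Theta$ is independent of $(\cH,S_g)$. If $j=L$ this is clear, because $S_g=[h]$. If $j<L$, mark the rounds of the epoch in which the live buffer of stage $j+1$ is watched. Permuting the first $D$ buffers in that stage's order does not change its watched set. So, given $\cH$, the pattern of marks is independent of $\Theta$ and its law is invariant under permutations of the rounds. The set $S_g$ is this pattern read at $h$ distinct rounds, and its law does not depend on which rounds these are.

For every value of $(\rho,\xi)$, our list is a uniformly random sequence of $K$ distinct buffers. So the list, the pair $(\rho,\xi)$, and the pair $(\cH,S_g)$ are mutually independent. By Claim~\ref{clm:local}, $(\cH,S_g)$ determines $\Gamma$ and the script of every buffer. It follows that $U_1,\ldots,U_K$ are exchangeable given $\Gamma$, and that $(\Gamma,U)$ is independent of $(\rho,\xi)$. All conditions of Definition~\ref{def:exp} hold.

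By Claim~\ref{clm:local} again, the view $V$ is a function of $\cF$. Hence $H(Z_g\mid\cF)\le H(Z_g\mid V)$. Moreover, $Z_g$ is a function of $(V,M)$ and the noise bits of $g$. These bits are independent of $(\cF,\cU)$, which determines $(V,M)$. Hence $H(Z_g\mid\cF,\cU)=H(Z_g\mid V,M)$. The difference in the claim is therefore at most $I(M;Z_g\mid V)$, and Lemma~\ref{lem:relay} applies.
\end{proof}

We now sum over the relays of the epoch. Given $(\cF,\cU)$, each $Z_g$ depends only on the noise bits of $g$. These are independent for different relays, and independent of $(\cF,\cU,X,Y)$. Therefore
\begin{align*}
&I\big(X,Y;(Z_g)_g\mid\cF\big)\\
&\quad\le\sum_gH(Z_g\mid\cF)-H\big((Z_g)_g\mid\cF,\cU,X,Y\big)\\
&\quad=\sum_g\big[H(Z_g\mid\cF)-H(Z_g\mid\cF,\cU)\big].
\end{align*}
A buffer is live at most once per epoch. By \eqref{eq:watched} for stage $j+1$, the relays of stage $j<L$ in one wing satisfy $\sum_g|S_g|\le8\cdot2^jh^2$. For $j=L$ the sum is $D=2^Lh^2$, so the same bound holds. By Claim~\ref{clm:embed}, each stage of each wing contributes at most $344\,h^2b^2$.

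The rest of the record consists of messages sent by the two collectors $q_{2m}$. Each sends at most $8h^2$ recorded messages: by \eqref{eq:watched} if $L\ge1$, and because $D\le h^2$ if $L=0$. We charge $b$ bits for each. Altogether,
\[
I(X,Y;\text{record of the epoch}\mid\cF)\le688\,(L+1)\,h^2b^2 .
\]
The chain rule over the $h$ epochs and \eqref{eq:records} give
\[
I(X,Y;\Pi\mid\omega)\le688\,(L+1)\,h^3b^2 .
\]
The theorem follows from $L\le\log n$ and $h=O((1+T/n)\log n)$.
\end{proof}

\subsection{Stopping Time and Message Length}

\begin{theoremmain}[restated]
Every protocol with $b$-bit messages for all-to-all dissemination of $\ell$-bit values needs $\Omega\big(n(n\ell/(b^2\log^4n))^{1/3}\big)$ rounds, even on dynamic networks with in-degree and out-degree at most $2$.
\end{theoremmain}

\begin{proof}
Suppose that a protocol solves the task in $T$ rounds. Run it on the network above, with all terminals attached to both wings. Give the $4m$ collectors independent uniform values, and give every other node the value zero. The graphs are drawn independently of $\omega$, so the protocol succeeds with probability at least $9/10$.

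The output of the last trunk node is a function of $(\Pi,\omega)$. By Fano's inequality,
\[
I(X,Y;\Pi\mid\omega)\ge\tfrac9{10}\cdot4m\ell-1=\Omega(n\ell).
\]
In the first $m$ rounds this node receives nothing that depends on the collectors' values, so $T\ge m$ and $1+T/n=O(T/n)$. Theorem~\ref{thm:info} now gives $n\ell=O\big((T/n)^3b^2\log^4n\big)$, which is the claimed bound.
\end{proof}

\begin{corollary}\label{cor:log}
With values and messages of $\Theta(\log n)$ bits, all-to-all dissemination takes $\Omega(n^{4/3}/\log^{5/3}n)$ rounds.
\end{corollary}

\begin{corollary}\label{cor:header}
A protocol that solves all-to-all dissemination in $O(n)$ rounds has $b=\Omega(\sqrt{n\ell}/\log^2n)$. If in addition $b=O(\ell)$, then $b=\Omega(n/\log^4n)$.
\end{corollary}

By Lemma~\ref{lem:rlnc}, algebraic gossip with $\ell=n$ takes $O(n)$ rounds with $b=2n$. So the second statement is tight up to the logarithmic factor. The first is matched, up to logarithmic factors in time and length, by the approach of Haeupler and Karger \cite{HK}. Their result is stated for undirected graphs, so we prove the directed version in the Appendix.

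\begin{theorem}[after \cite{HK}]\label{thm:upper}
For $\log n\le\ell\le n$, there is a protocol with $b=O(\sqrt{n\ell}\log n)$ that completes all-to-all dissemination on every dynamic network in $O(n\log n)$ rounds, with probability at least $1-1/n$.
\end{theorem}

\begin{corollary}\label{cor:threshold}
For $\log n\le\ell\le n$, all-to-all dissemination can be solved in $\tilde O(n)$ rounds with $\tilde O(\sqrt{n\ell})$-bit messages, and every protocol that solves it in $\tilde O(n)$ rounds uses $\tilde\Omega(\sqrt{n\ell})$-bit messages.
\end{corollary}

\section{Counting Is Polynomially Slower Than Flooding}\label{sec:count}

Any single message can be flooded in $n-1$ rounds. One might therefore hope that tasks with a short answer avoid the lower bound. We show that counting, the basic task of \cite{KLO}, does not. In this section the nodes know only that their number is between $n/2$ and $n$, and they must output it exactly.

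\begin{theorem}\label{thm:count}
Every counting protocol with $b$-bit messages needs $\Omega\big(n(n/(b^2\log^4n))^{1/3}\big)$ rounds, even on dynamic networks with in-degree and out-degree at most $2$. For $b=O(\log n)$ this is $\Omega(n^{4/3}/\log^2n)$.
\end{theorem}

Following Kuhn and Oshman \cite{KO}, we encode set disjointness by nodes that are heard by one side or by both. A bound on communication would not suffice here, since the two sides send $2Tb$ bits. We use the bound on information due to Bar-Yossef \emph{et al.}

\begin{lemma}[\cite{BJKS}]\label{lem:disj}
There is a distribution on pairs $X,Y\subseteq[m]$ with the following property. If a private-coin two-party protocol decides whether $X\cap Y=\emptyset$ with error at most $1/10$ on every input, then its transcript has mutual information $\Omega(m)$ with $(X,Y)$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:count}]
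Suppose that a protocol counts in $T$ rounds. Alice holds $X\subseteq[m]$ and Bob holds $Y\subseteq[m]$. In the network of Section~\ref{sec:general}, attach the terminals in $X$ to the left wing and those in $Y$ to the right wing, and omit the other terminals. The number of nodes is $n-m+|X\cup Y|$.

Alice draws $\omega$ and sends it to Bob. She privately makes the random choices for the left wing, and he makes those for the right wing. Alice simulates the trunk, the left wing, and the terminals in $X$. Bob simulates the trunk, the right wing, and the terminals in $Y$. In each round, both announce the message that their wing sends to $p_1$. This suffices for the simulation, because a terminal hears only the trunk and does not know who hears it.

At the end they announce $|X|$ and $|Y|$. They declare the sets disjoint if the last trunk node outputs $n-m+|X|+|Y|$. The error is at most $1/10$ on every input.

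The transcript is $(\omega,\Pi,|X|,|Y|)$. By Lemma~\ref{lem:disj},
\[
I(X,Y;\Pi\mid\omega)+2\log(m+1)=\Omega(m).
\]
As before $T\ge m$, since the last trunk node learns nothing about $(X,Y)$ earlier. Theorem~\ref{thm:info} gives the result.
\end{proof}

The protocol of Theorem~\ref{thm:upper} needs the number of nodes only within a factor of two, and it can be run on the identifiers. So the message length required for counting in near-linear time is $\tilde\Theta(\sqrt n)$.

\section{Conclusions}\label{sec:concl}

On directed dynamic graphs, no protocol attains the linear stopping time of algebraic gossip with short messages. Near-linear time requires $\tilde\Theta(\sqrt{n\ell})$ bits per message, which is what algebraic gossip over blocks of values uses. Messages that are shorter by a polynomial factor force a polynomial slowdown, already at degree two.

Two questions are not settled here. The first is the exact stopping time below this threshold. We do not know whether the exponent $4/3$ is optimal. The cube in Theorem~\ref{thm:info} has three sources: the pool is replaced in each of $h$ epochs, its size is proportional to the number $h$ of turns of a relay, and each buffer collects up to $h$ chain messages.

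The second concerns undirected dynamic graphs, the setting of \cite{KLO,HK}. Our proof needs one-way links. A decoy must not notice that it is being heard, and a buffer must not hear its collector. Whether symmetric links allow near-linear time with short messages remains open.

\appendix

\subsection{Proof of Lemma \ref{lem:rlnc}}

This is the projection argument of \cite{Hae}. Fix a nonzero $\mu\in\mathbb F_2^k$, and consider the set of nodes that hold a coefficient vector not orthogonal to $\mu$. It is nonempty at the start. Until it contains all nodes, some edge leaves it in every round, and the head of that edge joins it with probability at least $1/2$. By Hoeffding's inequality, the probability that the set is incomplete after $8(n+k)$ rounds is at most $e^{-9(n+k)/4}\le2^{-(n+k)}$.

By a union bound over $\mu$, with probability at least $1-2^{-n}$ no node's span is orthogonal to a nonzero vector. Then all spans have dimension $k$, and every node can decode. \hfill$\square$

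\subsection{Proof of Lemma \ref{lem:smooth}}

Let $\bar P$ be the average of the $2^b$ distributions. At a point $z$ write
\[
p=P_a(z),\qquad q=P_{a'}(z),\qquad r=q+\bar P(z)/N,
\]
and define $Q(z)=r/(1+1/N)$. Then $p\le\Lambda r$, where $\Lambda=N2^b$ satisfies $16\le\Lambda\le2^{2b}$. Points with $r=0$ can be ignored. Since $\sum_z(r-p)=1/N\ge\ln(1+1/N)$,
\begin{equation}\label{eq:phi}
(\ln2)\,\KL(P_a\|Q)\le\sum_z\Big(p\ln\frac pr-p+r\Big).
\end{equation}

Put $\delta(p,r)=(p-r)^2/(p+r)$, with $\delta(0,0)=0$. If $p\le3r$, then $\ln x\le x-1$ bounds the summand in \eqref{eq:phi} by $(p-r)^2/r\le4\delta(p,r)$. If $p>3r$, the summand is at most $p\ln\Lambda$, and $\delta(p,r)\ge p/3$. In both cases it is at most $3(\ln\Lambda)\delta(p,r)$. Hence
\[
\KL(P_a\|Q)\le6b\sum_z\delta(p,r).
\]
We have $\partial\delta/\partial r=1-4p^2/(p+r)^2\le1$, so
\[
\sum_z\delta(p,r)\le\sum_z\delta(p,q)+1/N .
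\]
Finally, apply Pinsker's inequality to the posterior law of the fair bit in the definition of $\JS$:
\begin{align*}
(\ln2)\,\JS(P_a,P_{a'})&\ge\sum_z\frac{p+q}2\cdot2\Big(\frac p{p+q}-\frac12\Big)^2\\
&=\frac14\sum_z\delta(p,q).
\end{align*}
Since $4\ln2<3$, the lemma follows. \hfill$\square$

\subsection{Proof of Theorem \ref{thm:upper}}

As in \cite{HK}, we first gather values by random forwarding and then code over randomly chosen blocks. A \emph{token} is a value together with its owner's identifier, so it has $O(\ell)$ bits. For a sufficiently large constant $c$, put
\[
s=\big\lceil\sqrt{n/\ell}\,\log n\big\rceil,\qquad k=\big\lceil c\,(n/s)\log n\big\rceil .
\]
Then $\log n\le s\le n/2$ and $k=O(\sqrt{n\ell})=O(n)$.

\emph{Gathering.} For $cn$ rounds, every node sends a uniformly random set of $s$ of its tokens, or all of them if it has fewer. As long as a token is not known to all nodes, an edge leaves its set of holders, so the token gains a holder with probability at least $s/n$ per round. By a Chernoff bound and a union bound, with probability at least $1-n^{-2}$ every token $x$ ends with $n_x\ge s$ holders. From now on, ``holder'' refers to this moment.

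\emph{Delivery.} Repeat the following $\lceil2\log n\rceil+1$ times.
\begin{enumerate}
\item Each node splits the undelivered tokens it holds into blocks of $s$ tokens, padding the last block. It gives each block a random key of $\lceil10\log n\rceil$ bits. The keys are distinct except with probability at most $n^{-6}$.
\item For $n$ rounds, each node sends the $k$ smallest keys it knows. Each of the $k$ globally smallest keys is forwarded by every node that knows it, so all nodes learn these keys.
\item The corresponding blocks, or all blocks if there are fewer than $k$, are numbered by key and delivered using Lemma~\ref{lem:rlnc}.
\end{enumerate}
One repetition takes $O(n)$ rounds. Messages have $O(s\ell+k\log n)=O(\sqrt{n\ell}\log n)$ bits.

Let $\Psi\le n^2$ be the sum of $n_x$ over the undelivered tokens at the start of a repetition. There are at most $n+\Psi/s$ blocks. Consider an undelivered token with $n_x\ge\Psi/(2n)$. Since also $n_x\ge s$, the number of blocks is at most $3n\,n_x/s$. So the token lies in at least an $s/(3n)$ fraction of the blocks, and it is missed with probability at most $e^{-ks/(3n)}\le n^{-3}$.

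The other tokens contribute at most $\Psi/2$ to the sum. Thus each repetition halves $\Psi$, except with probability $O(n^{-2})$. With probability at least $1-1/n$ all steps succeed, and then $\Psi=0$ at the end. \hfill$\square$

\end{document}
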